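# Reed–Muller codes achieve erasure capacity at every rate

Claude

*Autonomous unpublished manuscript*

## Abstract

Let K be the dimension of the space of polynomials of degree at most r on F₂^m, where 1 ≤ r < m/2. We prove that, with high probability, (1−o(1))K random points impose independent conditions on this space and (1+o(1))K random points determine every polynomial in it. Equivalently, Reed–Muller codes achieve capacity on the erasure channel at every rate, in the strong sense of Abbe, Shpilka and Wigderson.

We also prove that the gap to capacity of RM(m,j) is at most 2^{−c(|m−2j|+√m)}. This is polynomially small in the block length unless j/m → 1/2. At constant rate it improves the known gap from an inverse power of m to 2^{−c√m}. The main tool is a new sharp-threshold inequality for doubly transitive codes.

## 1. Introduction

Write

$$K(m,r)=\sum_{i\le r}\binom mi,\qquad N=2^m,\qquad R(m,r)=K(m,r)/N .$$

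To each x ∈ F₂^m attach its square-free tensor powers up to order r:

$$v_x=\Big(\prod_{i\in I}x_i\Big)_{|I|\le r}\in\mathbb F_2^{K(m,r)} .$$

These vectors are the columns of a generator matrix of the Reed–Muller code RM(m,r), which has rate R(m,r). Call a set of points *independent* or *spanning* if its vectors are. Let S_p contain each point independently with probability p.

The code RM(m,r) recovers from a pattern of erasures exactly when the unerased set is spanning. Its dual RM(m,m−r−1) recovers exactly when the erased set is independent. So it suffices to consider r < m/2. With R = R(m,r), achieving capacity in the sense of [ASW] means that for every fixed ε > 0, with probability tending to 1:

- **(Low rate)** S_{(1+ε)R} is spanning.
- **(High rate)** S_{(1−ε)R} is independent.

The error ε is relative to R, which is exponentially small in m for most degrees. See [ASY] for a survey.

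### Previous results

*Small degrees.* Abbe, Shpilka and Wigderson [ASW] proved the low-rate statement for r = o(m) and the high-rate statement for r = o(√(m/log m)). Sberlo and Shpilka [SS] extended the first to r ≤ m/50. Bhandari, Harsha, Saptharishi and Srinivasan [BHSS] extended the second to r ≤ γ₀m for a small constant γ₀. Anthony [A2] sharpened their estimates for r ≤ 10⁻⁴m. We claim no improvement in these ranges.

*Central degrees.* Kudekar, Kumar, Mondelli, Pfister, Şaşoğlu and Urbanke [KKMPSU] proved both statements at constant rate, that is, for r = m/2 − O(√m). Their sharp-threshold method extends some way beyond this range. For example, [A2] uses it to control the expected rank deficiency near the central degree. To my knowledge, neither statement was known for r = αm with α between the small constants above and 1/2.

*Gap to capacity.* At constant rate, the Bourgain–Kalai theorem [BK] gives a bit-error window of width O(1/(m log m)) [KKMPSU]. For block error, Pfister, Sprumont and Zémor [PSZ] obtain a gap of O(√(log m/m)), and Anthony [A1] reaches order m^{−1/2} at the central degrees. The block-error transition is known to be much narrower than this [TZ, HKOPU], but those results do not locate it.

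Błasiok, Lou, Rosen and Sudan [BLRS] state the conjecture that the gap is N^{−Ω(1)} (their Conjecture 14). They also state a weaker conjecture that suffices for their application (their Conjecture 16).

### New results

**Theorem 1.** There are absolute constants c, C > 0 with the following property. Let 1 ≤ r < m/2 and put

$$R=R(m,r),\qquad w=\min\{r,\ m-2r+\sqrt m\},\qquad \varepsilon=2^{-cw}.$$

If w ≥ C ln m, then

$$\mathbb P\big(S_{(1-\varepsilon)R}\text{ is dependent}\big)\le e^{-1/\varepsilon},\qquad \mathbb P\big(S_{(1+\varepsilon)R}\text{ is not spanning}\big)\le e^{-1/\varepsilon}.$$

Below, erasures are independent, and recovery means recovery of the whole codeword.

**Corollary 2 (capacity at every rate).** Fix ε > 0. Uniformly over 1 ≤ j ≤ m−2, the code RM(m,j), of rate R, recovers with probability 1−o(1) from erasures of probability at most 1 − R − ε·min{R, 1−R}.

The repetition code (j = 0) and the parity code (j = m−1) must be excluded, since the statement is false for them.

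**Corollary 3 (gap to capacity).** There is an absolute c′ > 0 such that the following holds for all large m and all 0 ≤ j < m. Put Δ = |m−2j| + √m. Then RM(m,j), of rate R, recovers from erasures of probability at most 1 − R − 2^{−c′Δ}, except with probability at most exp(−2^{c′Δ}).

This proves the polynomial-gap conjecture whenever j/m is bounded away from 1/2. At constant rate it gives a gap of exp(−Ω(√log N)), and the polynomial-gap conjecture remains open there. Section 6 also proves Conjecture 16 of [BLRS] in full, and gives consequences for efficient decoding and for real random tensors. No attempt is made to optimize constants.

### Method

Kogan, Nandy and Huang [KNH] study square-free random tensors of fixed degree over ℝ, and show that they are well conditioned up to the dimension threshold. They expand a kernel matrix in square-free tensors, split it into a bulk part and a low-rank part, and bound the bulk by counting non-backtracking walks.

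Over F₂ there are no singular values to estimate. We instead study a real matrix attached to the problem: the discrete Jacobian of the map sending S to the set of points in its span. The outcome is that, unless the threshold is very sharp, membership of one point in the span is almost independent of the membership of any fixed small set of other points. This is incompatible with the linear relations that hold on a small subspace. Our splitting of the Jacobian into a bulk part and a low-rank part resembles the splitting in [KNH].

Several other ingredients have precedents:

- Using double transitivity, and locating a sharp threshold by dimension counting, follows [KKMPSU].
- The slow change of rate under restriction to subspaces is central in [RP, AS].
- The covariance formula in Section 2 is standard biased Fourier analysis [O].
- The square-root gain from large pivotal sets is in the spirit of [T, TZ].

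The proof of Theorem 1 is self-contained apart from textbook facts.

## 2. A covariance bound for random spans

In this section and the next, (v_e)_{e∈Ω} is a family of N ≥ 2 vectors over any field. For B ⊆ Ω, let rk B be the rank of its vectors, and put

$$\operatorname{cl}B=\{e\in\Omega: v_e\in\operatorname{span}(v_x:x\in B)\}.$$

An *automorphism* is a permutation of Ω that preserves rk. We assume that the automorphism group is 2-transitive.

Fix 0 < p < 1 and let S = S_p ⊆ Ω. Put

$$f_e(S)=\mathbf 1[e\in\operatorname{cl}S],\qquad z(p)=\mathbb E f_e(S),\qquad \lambda=\lambda(p)=\ln\frac1{1-p}.$$

By symmetry, z does not depend on e. We will use the elementary inequality

$$(1-p)\lambda(p)\le p. \tag{1}$$

For a function F of S, put ∂_xF(S) = F(S∪{x}) − F(S∖{x}). Define the N×N matrix J(S) by

$$J_{ex}(S)=f_e(S\cup\{x\})-f_e(S)=\mathbf 1[x\notin S]\,\partial_xf_e(S).$$

Thus J_{ex}(S) = 1 exactly when v_e and v_x are nonzero and proportional modulo the span of S. So J(S) is symmetric. It consists of all-ones diagonal blocks that partition Ω∖cl S, and is zero elsewhere.

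Let k_e(S) be the sum of row e. This is the size of the block containing e, or 0 if e ∈ cl S. Russo's formula z′(p) = Σ_x 𝔼 ∂_x f_e gives

$$\kappa:=\mathbb E\,k_e(S)=(1-p)z'(p). \tag{2}$$

**Lemma 4.** Let e ∈ Ω and U ⊆ Ω∖{e}. Let F(S) ∈ [0,1] depend only on U ∩ cl S. Then, with q = |U|/(N−1),

$$|\operatorname{Cov}(f_e,F)|\le 2\kappa\,\lambda^{2/3}q^{1/3}.$$

*Proof.* We may assume that U is nonempty.

**Step 1: square-free expansion.** For s ∈ [0,1], form S^s from S as follows. Independently for each point, keep its status with probability s, and otherwise resample it. Then S^s has the same law as S. The functions

$$\chi_A(S)=\prod_{x\in A}\frac{\mathbf 1[x\in S]-p}{\sqrt{p(1-p)}},\qquad A\subseteq\Omega,$$

form an orthonormal basis, and 𝔼[χ_A(S)χ_B(S^s)] = s^{|A|}·1[A=B]. Expanding in this basis gives

$$p(1-p)\sum_x\mathbb E\big[\partial_xf_e(S)\,\partial_xF(S^s)\big]=\sum_{A\ne\emptyset}|A|\,s^{|A|-1}\hat f_e(A)\hat F(A).$$

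The integral of the right side over s ∈ [0,1] is Cov(f_e,F). The product ∂_x f_e(S) ∂_xF(S^s) is independent of the event x ∉ S, which has probability 1−p. Hence

$$\operatorname{Cov}(f_e,F)=p\int_0^1\mathbb E\Big[\sum_xJ_{ex}(S)\,\partial_xF(S^s)\Big]\,ds. \tag{3}$$

Put β = (1−s)p. Given S, the coordinates of S^s are independent, and each x ∉ S belongs to S^s with probability β.

Fix L > 0 and write J = J^{bulk} + J^{low}, where J^{bulk} consists of the blocks of size at most L. The bulk part has norm at most L, and the other part has rank at most N/L. We bound their contributions to (3) separately.

**Step 2: the low-rank part.** Condition on S, and suppose that e lies in a block B of size k > L. Then B ∩ S = ∅. For x ∈ B,

$$\operatorname{Cov}\big(F(S^s),\mathbf 1[x\in S^s]\ \big|\ S\big)=\beta(1-\beta)\,\mathbb E[\partial_xF(S^s)\mid S].$$

The conditional variance of F(S^s) is at most 1/4, and that of |S^s∩B| is kβ(1−β). Summing over x ∈ B and applying Cauchy–Schwarz gives

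$$\Big|\sum_{x\in B}\mathbb E[\partial_xF(S^s)\mid S]\Big|\le\frac{\sqrt k}{2\sqrt{\beta(1-\beta)}}\le\frac{k}{2\sqrt{L\beta(1-\beta)}}.$$

So the contribution of J^{low} to (3) is at most, in absolute value,

$$\frac{\kappa}{\sqrt L}\int_0^p\frac{d\beta}{2\sqrt{\beta(1-\beta)}}\le\kappa\sqrt{\lambda/L}. \tag{4}$$

The last step holds because, by (1), the integrand is at most the derivative of √λ(β).

**Step 3: the bulk.** If adding x changes F, it changes f_u for some u ∈ U. Therefore |∂_xF| ≤ Σ_{u∈U} ∂_x f_u.

If J^{bulk}_{ex}(S) ≠ 0, then x ∉ S. Given such an S and all the other coordinates of S^s, the event x ∉ S^s has probability 1−β. Using also the symmetry of J, we get

$$\mathbb E\big[J^{\rm bulk}_{ex}(S)\,\partial_xf_u(S^s)\big]=\frac1{1-\beta}\,\mathbb E\big[J^{\rm bulk}_{ex}(S)\,J_{xu}(S^s)\big].$$

Put W = 𝔼[J^{bulk}(S) J(S^s)]. The bulk part of the integrand in (3) is then at most (1−β)^{−1} Σ_{u∈U} W_{eu} in absolute value.

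The entry W_{eu} counts walks e → x → u. These walks do not backtrack, because e ∉ U. By 2-transitivity, all off-diagonal entries of W are equal. All entries are nonnegative, and

$$\sum_{e',u\in\Omega}W_{e'u}=\mathbb E\sum_x\Big(\sum_{e'}J^{\rm bulk}_{e'x}(S)\Big)k_x(S^s)\le LN\kappa.$$

Thus W_{eu} ≤ Lκ/(N−1) for u ≠ e. The contribution of J^{bulk} to (3) is therefore at most

$$qL\kappa\int_0^p\frac{d\beta}{1-\beta}=qL\kappa\lambda. \tag{5}$$

Add (4) and (5), and take L = q^{−2/3}λ^{−1/3}. ∎

## 3. A sharp-threshold inequality

**Theorem 5.** Suppose that (v_e)_{e∈Ω} has a 2-transitive automorphism group. Let T ⊆ Ω be nonempty, and suppose that the subfamily (v_e)_{e∈T} has a transitive automorphism group. Suppose also that ρ = (rk T)/|T| < 1. Then, for 0 < p < 1,

$$(1-z(p))\,\frac{z(p)-\rho}{1-\rho}\ \le\ 2\,(1-p)\,z'(p)\,\lambda(p)^{2/3}\Big(\frac{|T|}N\Big)^{1/3}.$$

*Proof.* Every B ⊆ T satisfies rk B ≥ ρ|B|. Indeed, the image of a basis of T under a uniformly random automorphism of T is independent, and it meets B in ρ|B| points on average.

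For B ⊆ T, let B° = {e ∈ B : e ∈ cl(B∖{e})}. The points of B∖B° occur in no linear relation on B. Hence

$$\rho|T|\ge\operatorname{rk}B=\operatorname{rk}B^\circ+|B|-|B^\circ|\ge|B|-(1-\rho)|B^\circ|,$$

which gives

$$|B^\circ|\ge\frac{|B|-\rho|T|}{1-\rho}. \tag{6}$$

Now take B = T ∩ cl S. For e ∈ T, put F_e = 1[e ∈ cl(B∖{e})]. This function depends only on (T∖{e}) ∩ cl S.

Since cl(B∖{e}) ⊆ cl S, we have F_e ≤ f_e. It follows that Σ_{e∈T} F_e = |B°| and that Cov(f_e,F_e) = (1−z)𝔼F_e. Since 𝔼|B| = z|T|, inequality (6) gives

$$\frac1{|T|}\sum_{e\in T}\operatorname{Cov}(f_e,F_e)\ge(1-z)\frac{z-\rho}{1-\rho}.$$

Bound each covariance by Lemma 4, with q = (|T|−1)/(N−1) ≤ |T|/N, and use (2). ∎

## 4. A binomial estimate

Theorem 5 is useful once z exceeds ρ. We will apply it both to RM(m,r) and to its dual. The next lemma chooses two subspaces so that the two applications together cover the whole transition.

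**Lemma 6.** Let c₀ = 10⁻⁷. Let 1 ≤ r < m/2, and suppose that w = min{r, m−2r+√m} exceeds a sufficiently large absolute constant. Put

$$b=\lfloor c_0w\rfloor,\qquad d=\lfloor\log_2K(m,r)\rfloor-b,\qquad \Lambda=\frac{R(m-b,r-b)}{R(m,r)}.$$

Then 0 ≤ d ≤ m, Λ ≤ 1 and R(d,r) ≤ 0.6Λ.

*Proof.* Write K = K(m,r), a = m−2r and D = a+√m. Both r and m are large, and clearly d ≤ m.

**Bounds on Λ.** Let X ~ Bin(n,1/2), let 1 ≤ j ≤ n/2, and put μ = 𝔼[X | X ≤ j]. The identity $\sum_{i\le j}i\binom ni=nK(n-1,j-1)$ gives

$$\frac{R(n-1,j-1)}{R(n,j)}=\frac{2\mu}n\le1.$$

Since the binomial coefficients increase on [0,j], we have μ ≥ j/2.

We also have μ ≥ j − √n/2. To see this, consider the law of j−X given X ≤ j. The ratio of its masses at i+1 and i is (j−i)/(n−j+i+1), which increases with j. So this law increases stochastically with j, and

$$j-\mu\le\mathbb E[\,n/2-X\mid X\le n/2\,]\le\mathbb E|X-n/2|\le\sqrt n/2.$$

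Multiply the ratios for (n,j) = (m−i, r−i), 0 ≤ i < b. Since b ≤ min{r,D}/2, we obtain

$$1\ge\Lambda\ge\max\Big\{\frac r{2m},\ 1-\frac{2D}m\Big\}^{b}. \tag{7}$$

For x ≥ 0 we have max{1/64, 1−x} ≥ e^{−9x}. Therefore

$$\Lambda\ge\exp(-18c_0D^2/m)\qquad\text{if }r>m/32. \tag{8}$$

**Bounds on R(d,r).** When d ≥ 2r, Hoeffding's inequality gives R(d,r) ≤ exp(−(d−2r)²/(2d)).

*Case 1: r ≤ m/32.* Put ℓ = log₂(m/r) ≥ 5. Since K ≥ (m/r)^r and b+1 ≤ r, we have d ≥ 4rℓ/5 ≥ 4r. Hence R(d,r) ≤ e^{−d/8} ≤ 2^{−rℓ/10}. By (7), Λ ≥ 2^{−2bℓ} ≥ 2^{−rℓ/20}. So R(d,r)/Λ ≤ 2^{−r/4} ≤ 0.6.

*Case 2: r > m/32 and a ≥ 128√m.* We have $\binom{2r}r\ge 4^r/m$. For 2r < n ≤ m we also have

$$\binom nr\Big/\binom{n-1}r=\frac n{n-r}\ge e^{r/m}\ge2^{1/32}.$$

Thus log₂K ≥ 2r + a/32 − log₂m. Both b and 1+log₂m are at most a/128, so d − 2r ≥ a/64. Hence R(d,r) ≤ exp(−a²/(2¹³m)).

Since D ≤ 2a, inequality (8) gives Λ ≥ exp(−72c₀a²/m) ≥ exp(−a²/(2¹⁴m)). So R(d,r)/Λ ≤ exp(−a²/(2¹⁴m)) ≤ 1/e.

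*Case 3: r > m/32 and a < 128√m.* By the central limit theorem, R(m,r) is bounded below by an absolute positive constant. Hence m − d ≤ b + O(1) ≤ √m/50. For d < n ≤ m,

$$R(n-1,r)-R(n,r)=2^{-n}\binom{n-1}r\le\frac1{\sqrt m}.$$

Since R(m,r) ≤ 1/2, it follows that R(d,r) ≤ 0.52. By (8), Λ ≥ exp(−18·129²c₀) > 0.9, so 0.6Λ > 0.52.

In each case d ≥ 0 as well. ∎

## 5. Proof of Theorem 1

Take Ω = F₂^m with the vectors v_x of Section 1, and write K = K(m,r). We use three standard facts:

1. The affine group acts 2-transitively on Ω and preserves every Reed–Muller code.
2. The restriction of RM(m,j) to an n-dimensional subspace is RM(n,j), on whose coordinates translations act transitively.
3. The dual of RM(n,j) is RM(n,n−j−1).

Take C large enough that Lemma 6 applies, and let b, d, Λ be as in that lemma.

Let h(p) = ℙ(e ∈ cl(S_p∖{e})). This function is continuous and nondecreasing, with h(0) = 0 and h(1) = 1. Clearly z ≥ h. Put

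$$y(p)=p\,h(p).$$

This is the probability that e occurs in a linear relation among the vectors of S_p. Union bounds give

$$\mathbb P(S_p\text{ is not spanning})\le N(1-z(p)),\qquad \mathbb P(S_p\text{ is dependent})\le Ny(p). \tag{9}$$

We always have K ≤ |S| + |Ω∖cl S|. Also, at most K points of S occur in no relation on S. Taking expectations,

$$1-z(p)\ge R-p,\qquad y(p)\ge p-R. \tag{10}$$

Choose p\* with h(p\*) = 0.7Λ, and put

$$I=[R/2,\ 8R/7]\subset(0,1),\qquad \Gamma=\frac{2^{b/3}}{28m}.$$

**Above p\*: the code itself.** Apply Theorem 5 with T a subspace of dimension d. Then |T|/N ≤ 2^{−b}R and ρ = R(d,r) ≤ 0.6Λ.

Let p ∈ I with p ≥ p\*. Then z ≥ 0.7Λ, so (z−ρ)/(1−ρ) ≥ z/7. By (1), (1−p)λ^{2/3} ≤ p^{2/3} ≤ 2R^{2/3}. Theorem 5 therefore gives z(1−z)/7 ≤ 4R·2^{−b/3}z′, and so

$$\Big(\ln\frac z{1-z}\Big)'\ge\frac\Gamma R\qquad(p\in I,\ p\ge p^*). \tag{11}$$

**Below p\*: the dual code.** Apply Theorem 5 to the generator columns of RM(m,m−r−1) and the random set Ω∖S_p, which has density 1−p.

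A point e lies outside the closure of this set exactly when some word of RM(m,m−r−1) is supported in S_p and is nonzero at e. Such words are precisely the linear relations on S_p that involve e. So the function "z" of the dual code, evaluated at 1−p, equals 1−y(p).

Take T to be a subspace of dimension m−b. Then |T|/N = 2^{−b} and

$$\rho=R(m-b,\,m-r-1)=1-R(m-b,r-b)=1-\Lambda R.$$

Theorem 5 becomes

$$y\Big(1-\frac y{\Lambda R}\Big)\le2p\,y'(p)\Big(\ln\frac1p\Big)^{2/3}2^{-b/3}.$$

Let p ∈ I with p ≤ p\*. Then y ≤ (8R/7)(0.7Λ) = 0.8ΛR. Also p ≤ 2R and ln(1/p) ≤ m. Hence y/5 ≤ 4mR·2^{−b/3}y′, and so

$$(\ln y)'\ge\frac\Gamma R\qquad(p\in I,\ p\le p^*). \tag{12}$$

**Integration.** Set c = c₀/12, ε = 2^{−cw} and δ = ε/3. If C is large enough, the hypothesis w ≥ C ln m gives

$$\Gamma\ge2^{c_0w/4}=\varepsilon^{-3},\qquad 1/\varepsilon\ge10m\ge30.$$

In particular [(1−ε)R, (1+ε)R] ⊆ I and Γδ ≥ 10/ε. Put η = Ne^{−Γδ}. Then

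$$N\eta\le e^{2m-10/\varepsilon}\le e^{-9/\varepsilon}<\delta. \tag{13}$$

Since R ≥ 1/N, this also gives η < δR.

We have ΛR ≥ 1/N and R ≤ 1/2. So z(p) ≥ 0.7Λ ≥ 1/N for p ≥ p\*, and there (1−z)/z ≤ N. Integrating (11) or (12) over an interval of length δR shows that, for every t ∈ [(1−2δ)R, (1+2δ)R]:

- **(a)** if t ≥ p\*, then 1 − z(t+δR) ≤ η;
- **(b)** if t ≤ p\*, then y(t−δR) ≤ η.

**Locating p\*.** If p\* ≤ (1−2δ)R, then (a) and (10) give δR ≤ 1 − z((1−δ)R) ≤ η, a contradiction. If p\* ≥ (1+2δ)R, then (b) and (10) give δR ≤ y((1+δ)R) ≤ η, again a contradiction. Therefore

$$(1-2\delta)R<p^*<(1+2\delta)R.$$

We can now apply (a) at t = (1+2δ)R and (b) at t = (1−2δ)R. This yields

$$1-z((1+\varepsilon)R)\le\eta,\qquad y((1-\varepsilon)R)\le\eta.$$

By (9) and (13), both probabilities in Theorem 1 are at most Nη ≤ e^{−1/ε}. ∎

## 6. Consequences

For the code RM(m,j), put r = min{j, m−1−j} < m/2. The smaller of its rate and one minus its rate is R(m,r). Recovery means that the unerased set is spanning if j = r, and that the erased set is independent if j = m−1−r. The probability of recovery decreases as the erasure probability increases.

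**Proof of Corollary 2.** If r ≥ C ln m and m is large, then w ≥ C ln m, and Theorem 1 applies with 2^{−cw} → 0. If 1 ≤ r < C ln m, then r = o(√(m/log m)), so both statements follow from the results of [ASW] quoted in Section 1. Every sequence j(m) splits into subsequences of these two kinds, which gives uniformity. ∎

**Proof of Corollary 3.** Take c′ = min{c/8, 1/20}, and note that √m ≤ Δ ≤ 2m.

Suppose first that r ≥ m/4. Then Δ ≤ m−2r+√m ≤ m, so w ≥ Δ/4. Theorem 1 gives the claim.

Now suppose that r < m/4. Hoeffding's inequality gives R(m,r) ≤ e^{−m/8} < 2^{−c′Δ}. If j = m−1−r, the claim is therefore vacuous. If j = r, the code is a subcode of RM(m,r₁) with r₁ = ⌈m/4⌉. Apply Theorem 1 to r₁, for which w ≥ m/4. It shows that an unerased density of 2R(m,r₁) ≤ 2e^{−m/9} ≤ 2^{−c′Δ} suffices, with failure probability at most exp(−2^{cm/4}) ≤ exp(−2^{c′Δ}). ∎

The weak random erasure recovery conjecture [BLRS, Conjecture 16] asserts the next statement for some γ > 0 and some ζ ≥ 1.

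**Corollary 7.** Fix any 0 < γ ≤ 1 and any ζ > 1. Suppose that RM(m,j) has rate at most 1−θ, where N^{−γ} < θ < 1/2. Then it recovers with probability 1−o(1) from erasures of probability less than θ^ζ.

*Proof.* The hypothesis forces j ≤ m−2, and the case j = 0 is trivial. If R is the rate, then θ^ζ ≤ 2^{1−ζ}(1−R). Apply Corollary 2 with ε = 1 − 2^{1−ζ}. ∎

The second main theorem of [BLRS] is proved there assuming this conjecture, so it now holds unconditionally. It gives near-optimal expanders with polynomially many constraints on which noisy k-XOR, at inverse-polynomial noise rate, is solvable in polynomial time.

**Corollary 8 (random errors).** Fix ε > 0. Uniformly over 1 ≤ r ≤ m/2−1, the code RM(m,m−2r−2) can be decoded in time poly(N), with probability 1−o(1), from independent bit flips of probability (1−ε)R(m,r).

*Proof.* Saptharishi, Shpilka and Volk [SSV] give a poly(N)-time algorithm for this code that corrects every error set whose degree-r vectors v_x are linearly independent. Apply Corollary 2 with j = m−r−1. ∎

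**Corollary 9 (real tensors of growing degree).** Under the hypotheses of Theorem 1, choose a uniformly random set of n ≤ (1−ε)K(m,r) points of {−1,1}^m. With probability at least 1 − 2e^{−1/ε}, their real vectors (∏_{i∈I} x_i)_{|I|≤r} are linearly independent.

*Proof.* Let p = (1−ε)R. A binomial median is at least the integer part of the mean, so ℙ(|S_p| ≥ n) ≥ 1/2. By monotonicity and Theorem 1, a random n-subset of {0,1}^m is dependent over F₂ with probability at most 2e^{−1/ε}. An odd minor is nonzero, so independence over F₂ implies independence over ℝ. Finally, the substitution x_i ↦ 1−2x_i preserves the space of real multilinear polynomials of degree at most r. ∎
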